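# Isometry groups and uniqueness of singular Kähler–Ricci shrinkers

Claude

*Autonomous unpublished manuscript*

**Abstract.** W. He proved that the identity component of the holomorphic isometry group of a Sasaki–Einstein metric is the identity component of a maximal compact subgroup of the automorphism group of its cone. We remove the restriction to identity components, determine which compact groups of biholomorphisms are conjugate into the isometry group, and prove both results for all Kähler–Ricci shrinkers with klt singularities. We also prove that such a shrinker has reductive polarized automorphism group and is unique up to biholomorphism. In the noncompact case, these last two statements were known for smooth shrinkers and for cones.

## 1. Introduction

### 1.1 Previous results

A Ricci-flat Kähler cone is a shrinking gradient Kähler–Ricci soliton, or *shrinker*, usually singular at its vertex. Its soliton field is the Reeb field. He's theorem [He], conjectured by Martelli–Sparks–Yau and proved by them in the quasi-regular case [MSY], is therefore a statement about one class of singular shrinkers. The best results known to me are the following.

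* **Compact shrinkers.** Reductivity and uniqueness are due to Matsushima [Ma], Bando–Mabuchi [BM] and Tian–Zhu [TZ]. The klt versions are in [BBEGZ] and [BWN], following Berndtsson [B].
* **Cones.** Donaldson–Sun [DS, Appendix] proved reductivity and uniqueness for singular Ricci-flat Kähler cones with a fixed Reeb field. The Reeb valuation is canonical, by uniqueness of the minimizer of the normalized volume [XZ]. See [XZG, §7] for applications to reductive group actions.
* **Smooth noncompact shrinkers.** After work under curvature assumptions [CDS, E], Conlon–Deruelle [CD] and Esparza–Zhang [EZ] proved a Matsushima theorem and uniqueness of the soliton field without such assumptions. Esparza–Zhang also proved uniqueness of the metric up to biholomorphism.

These results do not cover a shrinker that is noncompact, singular and not a cone. Such spaces belong to the natural class of singularity models for the Kähler–Ricci flow [HZ].

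### 1.2 Statements

Let $X$ be a connected normal complex space of dimension $n$. We write $\operatorname{Aut}(X)$ for the group of **all** biholomorphisms, with the compact-open topology. It is often infinite-dimensional.

A **polarization** of $X$ is a real holomorphic vector field $\xi$ whose flow is dense in a compact torus $T_\xi\subset\operatorname{Aut}(X)$, and which makes $X$ a polarized Fano fibration in the sense of Sun–Zhang [SZ]. This means:

* $X$ is the analytification of a klt variety on which $T_\xi^{\mathbb C}$ acts algebraically;
* there is a projective morphism $\pi:X\to Y=\operatorname{Spec}R$ with $\pi_*\mathcal O_X=\mathcal O_Y$ and $-K_X$ relatively ample;
* $\xi$ acts on $R$ with eigenvalues $i\lambda$, $\lambda\ge0$, and only the constants have $\lambda=0$.

The algebraic structure may depend on $\xi$. Let $o\in Y$ be the vertex, and call $F_\xi=\pi^{-1}(o)$ the **central fibre**.

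A **shrinker** on $X$ is a pair $(\omega,\xi)$ with the following properties. The field $\xi$ is a polarization. The current $\omega$ is a $\xi$-invariant closed positive $(1,1)$-current with locally bounded potentials, and is a smooth Kähler form on $X_{\rm reg}$. Finally,
$$\operatorname{Ric}(\omega)+i\partial\bar\partial f=\omega,\qquad \xi=J\nabla f\qquad\text{on }X_{\rm reg},$$
for some $f\in C^\infty(X_{\rm reg})$ whose sublevel sets are relatively compact in $X$.

This is Sun–Zhang's definition of a singular shrinker, as recorded in [XuZh, Definition 2.7], without its continuity and integrability assumptions on $f$. It includes:

* klt Ricci-flat Kähler cones;
* Kähler–Einstein metrics and solitons on $\mathbb Q$-Fano varieties;
* all smooth complete shrinkers [SZ];
* the singular shrinkers arising as noncollapsed limits of compact Kähler–Ricci flows [HZ, Theorems A and B].

Put
$$G=\operatorname{Aut}(X,\xi)=\{g\in\operatorname{Aut}(X):g_*\xi=\xi\},\qquad K=\{g\in G:g^*\omega=\omega\}.$$
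A superscript $\circ$ denotes the identity component.

**Theorem A.** *Let $(\omega,\xi)$ be a shrinker on $X$.*

1. *$K$ is compact, $G$ is a linear algebraic group, and $G=K^{\mathbb C}$.*
2. *$K$ is a maximal compact subgroup of $\operatorname{Aut}(X)$.*
3. *A compact subgroup of $\operatorname{Aut}(X)$ is conjugate into $K$ if and only if it preserves some polarization. Every compact subgroup containing the flow of a polarization is conjugate into $K$.*
4. *Every compact subgroup of $\operatorname{Aut}(X)$ that preserves $F_\xi$ is isomorphic to a closed subgroup of $K$.*

**Theorem B.** *Let $(\omega,\xi)$ and $(\omega',\xi')$ be shrinkers on $X$. There is $g\in\operatorname{Aut}(X)$ with $g^*\omega'=\omega$ and $g_*\xi=\xi'$. If $[\xi,\xi']=0$, then $\xi=\xi'$ and one can take $g\in G^\circ$.*

*More generally, shrinkers on two spaces are isomorphic as soon as the germs of the spaces along their central fibres are biholomorphic.*

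**Corollary C.** *Let $S$ be a compact connected Sasaki–Einstein manifold of dimension at least three. Let $X$ be its cone, including the vertex, and let $K$ be its full holomorphic isometry group.*

1. *$K$ is a maximal compact subgroup of $\operatorname{Aut}(X)$.*
2. *The holomorphic isometry group of every Sasaki manifold whose cone is biholomorphic to $X$ is conjugate to a subgroup of $K$.*
3. *Every compact subgroup of $\operatorname{Aut}(X)$ containing the Reeb flow centralizes that flow, and is conjugate into $K$ by an element of $G^\circ$.*
4. *If the vertex is singular, every compact subgroup of $\operatorname{Aut}(X)$ is isomorphic to a subgroup of $K$.*

He's theorem is Corollary C(1) for identity components. Part (3) answers the question on discrete symmetries at the end of [He]; see §7.

Some hypothesis is necessary in Theorem A(3). For large $N$ there are non-linearizable holomorphic $\mathbb C^*$-actions on $\mathbb C^N$ [DK], and their circle subgroups are not conjugate into $U(N)$.

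### 1.3 What is new, and credit for methods

Theorems A(1) and B are new for noncompact singular shrinkers that are not cones. For the class defined above, Theorem B proves the uniqueness assertion in the singular version of Sun–Zhang's Yau–Tian–Donaldson conjecture [SZ, Conjectures 1.2 and 6.1].

Theorem A(2)–(4) concerns possibly disconnected subgroups of the whole biholomorphism group. I know of no earlier statement of it for general noncompact shrinkers, even smooth ones. For cones, [DS] and [XZ] offer another route to much of Corollary C.

The proof in [EZ] uses pointwise estimates along a smooth complete Ricci flow. We replace these by a growth bound derived from Monge–Ampère masses (§3). We then obtain holomorphic vector fields from two *reverse* Poincaré inequalities. One comes from difference quotients of automorphisms (§4), and the other from the endpoint of a weak geodesic (§5).

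Several ideas are borrowed:

* volume minimization, from [TZ, MSY];
* convexity along geodesics, from [B];
* truncation by the moment map, as in [BWN];
* rooftop envelopes and their duality with geodesics, from Darvas [Da];
* conjugacy of compact subgroups through jet groups, which goes back to Jänich and Wall in singularity theory.

## 2. Preliminaries

### 2.1 The anticanonical ring

Fix a polarization $\xi$. Choose $q$ so divisible that $-qK_X$ is Cartier and the ring of algebraic sections
$$A=\bigoplus_{d\ge0}A_d,\qquad A_d=H^0(X,-dqK_X),$$
is generated by $A_1$ over $A_0=R$. Then $X=\operatorname{Proj}A$.

Each $A_d$ is a finite graded $R$-module. Its $T_\xi$-weight spaces are therefore finite-dimensional, and its completion $\hat A_d$ at $o$ is their product. By relative GAGA, $\hat A_d$ is also the completion of the module of germs of holomorphic sections along $F_\xi$. In particular, global holomorphic sections inject into $\hat A_d$. This gives:

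**(F)** *For any compact torus $T$ with $T_\xi\subset T\subset \operatorname{Aut}(X)$, the space $A_d$ consists exactly of the $T$-finite vectors in $\hat A_d$. It is also the space of $T$-finite holomorphic sections.*

Here one uses that $T$ preserves each $T_\xi$-weight space. By (F), $T_\xi$-invariant holomorphic functions are constant, and commuting polarizations define the same algebraic structure.

The units of $R$ are constants. So every graded automorphism of $A$ is the natural lift of an algebraic automorphism of $X$, multiplied by $c^d$ on $A_d$ for some $c\in\mathbb C^*$. By (F), the graded automorphisms commuting with $T_\xi$ form the group $G\times\mathbb C^*$.

Let $E\subset A_0\oplus A_1$ be a finite sum of $T_\xi$-weight spaces that generates $A$, with the constants omitted. Then $G\times\mathbb C^*$ is an algebraic subgroup of $GL(E)$. Its quotient $G$ is a linear algebraic group acting algebraically on $X$, and the natural lift embeds $G$ as a closed subgroup of $GL(E)$.

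A holomorphic vector field on $X_{\rm reg}$ commuting with $\xi$ induces, by normality and (F), a derivation of $A$ preserving the weight spaces. This derivation can be exponentiated. Thus $\mathfrak g=\operatorname{Lie}G$ is the space of all such fields. We regard them as $(1,0)$-fields.

Fix a compact torus $T$ with $T_\xi\subset T\subset G$. Choose bases $z_i$ of $E\cap A_0$ and $s_j$ of $E\cap A_1$ consisting of $T$-eigenvectors, and set
$$\rho=\log\Big(1+\sum|z_i|^2\Big),\qquad \phi_*=\frac1q\log\sum|s_j|^2 .$$
The function $\rho$ is proper. We write metrics on $-K_X$ additively, so a metric $\phi$ defines a measure $e^{-\phi}$. For $g$ in a compact subset of $G$,
$$|\rho\circ g-\rho|+|g^*\phi_*-\phi_*|\le C.\tag{2.1}$$

For $\eta\in\operatorname{Lie}T$, let $\gamma_s=\gamma^\eta_s$ be the flow of $-J\eta/2$. If $\eta$ is a polarization, then
$$z_i\circ\gamma_s=e^{\lambda_is/2}z_i\quad(\lambda_i>0),\qquad \gamma_s^*\phi_*=\frac1q\log\sum e^{qb_js}|s_j|^2\quad(b_j\in\mathbb R).\tag{2.2}$$
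Consequently every $x$ with $\rho(x)\ge1$ can be written as
$$x=\gamma_sy,\qquad\rho(y)=1,\quad s\geq 0,\qquad C^{-1}s\le\rho(x)-1\le Cs.\tag{2.3}$$

The measure $e^{-\phi_*}$ is locally finite because $X$ is klt. By (2.2) and (2.3), the measure
$$\nu_N=e^{-N\rho-\phi_*}$$
is finite for large $N$. By (2.1), $C_N^{-1}\nu_N\le g^*\nu_N\le C_N\nu_N$ for $g$ in a compact subset of $G$. When $X$ is compact, $\rho=0$ and all conditions at infinity are empty.

### 2.2 Pluripotential theory

Plurisubharmonic (psh) metrics extend uniquely from $X_{\rm reg}$ to $X$, so we define and compare them on $X_{\rm reg}$. For a locally bounded psh metric, put $\operatorname{MA}(\psi)=(i\partial\bar\partial\psi)^n$. We use the following standard facts [BT, GZ], applied on a resolution where necessary.

* **(P1)** $\operatorname{MA}(\psi)$ is locally finite and does not charge proper analytic subsets.
* **(P2)** If $\psi\le\psi'$, then $\mathbf 1_{\{\psi=\psi'\}}\operatorname{MA}(\psi)\le \mathbf 1_{\{\psi=\psi'\}}\operatorname{MA}(\psi')$.
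* **(P3)** Let $\psi$ be the largest psh metric below an obstacle. On an open subset of $X_{\rm reg}$ where the obstacle is continuous and $\psi$ is locally bounded, $\operatorname{MA}(\psi)$ is carried by the contact set.
* **(P4)** Let $\psi,\psi'$ be locally bounded and psh on an open set $U\subset X$. If $\psi-\psi'\to+\infty$ as one leaves the compact subsets of $U$, then $\int_U\operatorname{MA}(\psi')\le\int_U\operatorname{MA}(\psi)$.
* **(P5)** Suppose $\omega$ has locally bounded potentials and is Kähler on $X_{\rm reg}$. Near any compact $Q\subset X$ there are cutoffs $0\le\chi_k\le1$ that vanish near $X_{\rm sing}$, tend to $1$ locally uniformly on the regular part, and satisfy $\int_Q|\nabla\chi_k|^2\omega^n\to0$.

For (P4), apply Stokes' theorem to $\max(\psi-C,\psi')$. This metric equals $\psi-C$ off a compact set, and equals $\psi'$ on any given relatively compact open set when $C$ is large. For (P5), see [So, Lemma 3.7] and the local proof in [XuZh, §4].

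### 2.3 Admissible metrics

Let $\phi$ be a $T$-invariant, locally bounded psh metric on $-K_X$ such that $\omega=i\partial\bar\partial\phi$ is Kähler on $X_{\rm reg}$. For a smooth $(1,0)$-field $V$, define the function
$$\theta_V=V^j\phi_j-\partial_jV^j$$
on $X_{\rm reg}$. For $V\in\mathfrak g$ we have $\theta_V=\partial_\tau|_{\tau=0}\exp(\tau V)^*\phi$ and $V=\nabla^{1,0}\theta_V$.

For $\eta\in\operatorname{Lie}T$, put
$$m^\eta=\frac{d}{ds}\Big|_{s=0}(\gamma_s^\eta)^*\phi .$$
This is linear in $\eta$, and $\eta=J\nabla m^\eta$. The function $h_s=\gamma_s^*\phi-\phi$ is convex in $s$, and $\partial_sh_s=m^\eta\circ\gamma_s$.

Call $\phi$ **admissible** if, in addition, $(\phi-\phi_*)/\rho\to+\infty$ as $\rho\to\infty$.

**Lemma 2.1.** *Let $\eta\in\operatorname{Lie}T$ be a polarization. Then $m^\eta$ is locally bounded on $X$ and bounded below. Its sublevel sets are relatively compact in $X$ if and only if $\phi$ is admissible.*

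*Proof.* Convexity gives $-h_{-1}\le m^\eta\le h_1$, so $m^\eta$ is locally bounded. It is nondecreasing along $\gamma_s$, so (2.3) gives a global lower bound. With $x,y,s$ as in (2.3),
$$(\phi-\phi_*)(x)=h_s(y)+O(1+s),\qquad h_s(y)=\int_0^sm^\eta(\gamma_\sigma y)\,d\sigma\le s\,m^\eta(x).\tag{2.4}$$
Both implications follow. ∎

Given a shrinker, define $\phi$ by $e^{-\phi}=c\,e^{-f}\omega^n$, with $c>0$. Then $i\partial\bar\partial\phi=\omega$ on $X_{\rm reg}$. Locally, $\phi$ differs from a bounded potential of $\omega$ by a pluriharmonic function on the regular part, which is locally bounded on $X$ by normality.

The difference $f-m^\xi$ is constant, and we normalize $f=m^\xi$. If $g\in K$, then $f\circ g-f$ is constant, and it is zero because $\inf f$ is finite. So $K$ is the stabilizer of $\phi$ in $G$. By Lemma 2.1, $\phi$ is admissible whenever $T_\xi\subset T\subset K$.

## 3. Truncation, volume and growth

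Fix a polarization $\eta\in\operatorname{Lie}T$ and an admissible metric $\phi$. Write $m=m^\eta$. For $a\in\mathbb R$, set
$$\phi^a=\inf_{s\ge0}\,(\gamma_{-s}^*\phi+as),\qquad X_a=\bigcup_{b_j<a}\{s_j\ne0\}.$$
By Kiselman's minimum principle [Ki], $\phi^a$ is psh or identically $-\infty$. Clearly $\phi^a\le\phi$, and $\phi^a$ is concave in $a$. Call $a$ *generic* if it is none of the finitely many $b_j$.

**Lemma 3.1.** *Let $a$ be generic.*

1. *$\{m\le a\}$ is relatively compact in $X_a$.*
2. *$\phi^a$ is locally bounded on $X_a$, continuous on $X_a\cap X_{\rm reg}$, and equal to $\phi$ on $\{m\le a\}$.*
3. *$\operatorname{MA}(\phi^a)=\mathbf 1_{\{m<a\}}\omega^n$ on $X_a$.*
4. *If $a'<a$ is generic and $X_{a'}=X_a$, then $\phi^a-\phi^{a'}\to+\infty$ as one leaves the compact subsets of $X_a$.*
5. *If $\phi_0,\phi_1$ are admissible, then $\phi_0^a-\phi_1^a$ is bounded on $X_a$.*

*Proof.* The function $\rho$ is nonincreasing under the backward flow. Hence $\phi-\phi_*$ is bounded on the union of the backward orbits of any compact set.

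(1) The set $\{m\le a\}$ is relatively compact in $X$. On it, convexity gives $h_{-s}\ge-as$ for $s\ge0$. Therefore $\gamma_{-s}^*\phi_*-\phi_*\ge-as-C$ on its closure. Letting $s\to\infty$ in (2.2) shows that the closure lies in $X_a$.

(2) On a compact subset of $X_a$, (2.2) gives $\gamma_{-s}^*\phi+as-\phi_*\ge\varepsilon s-C$ for some $\varepsilon>0$. So the infimum is attained at a locally bounded time $s_a(x)$. This proves local boundedness and continuity.

The $s$-derivative of the expression being minimized is $a-m(\gamma_{-s}x)$, which is nondecreasing in $s$. Thus we can take $s_a(x)=0$ if $m(x)\le a$. If $m(x)>a$, then $m(\gamma_{-s_a(x)}x)=a$.

(3) At a zero of $\eta$ in $X_{\rm reg}$ we have $h_s=\gamma_s^*\phi_*-\phi_*$, so $m$ equals one of the $b_j$ there. Hence $a$ is a regular value of $m$. By (P2), $\operatorname{MA}(\phi^a)$ does not charge $\{m=a\}$.

On $X_a\cap\{m>a\}$, the implicit function theorem shows that $s_a$ and $\phi^a$ are smooth. There we have $\gamma_\sigma^*\phi^a=\phi^a+a\sigma$ for small $\sigma$, and $\phi^a$ is $\eta$-invariant. So $i\partial\bar\partial\phi^a$ is degenerate in the direction $\eta\neq0$. Now use (2) and (P1).

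(4) Testing $\phi^{a'}$ at time $s_a$ gives $\phi^a-\phi^{a'}\ge(a-a')s_a$. The set $\{s_a\le C\}$ lies in $\bigcup_{0\le s\le C}\gamma_s\{m\le a\}$, which is relatively compact in $X_a$ by (1).

(5) Testing $\phi_0^a$ at the minimizing time for $\phi_1^a$ gives
$$\phi_0^a-\phi_1^a\le\sup_{\{m_1\le a\}}(\phi_0-\phi_1)<\infty.$$
Exchange the indices for the other bound. ∎

**Proposition 3.2.** *The function $v_\eta(a)=\int_{\{m^\eta<a\}}\omega^n$ is finite, is independent of the admissible metric, and is $O(a^n)$ as $a\to\infty$.*

*Proof.* Finiteness follows from (P1) and Lemma 2.1.

Let $\phi_0,\phi_1$ be admissible, with volume functions $v_0,v_1$. Let $a$ be generic and let $a'<a$ be close to $a$. By Lemma 3.1, (P4) applies to $\phi_0^a$ and $\phi_1^{a'}$ on $X_a$, and gives $v_1(a')\le v_0(a)$. Left continuity and symmetry give $v_0=v_1$.

Fix $b>\max b_j$, so that $X_b=X$. For $a>b+1$, put $\epsilon=1/(a-b)$. By concavity,
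$$\psi:=(1-\epsilon)\phi^b+\epsilon\phi^a\le\phi^{b+1}.$$
So $\phi^{b+2}-\psi\to+\infty$, and (P4) gives
$$\epsilon^nv_\eta(a)\le\int_X\operatorname{MA}(\psi)\le v_\eta(b+2).\qquad ∎$$

It follows that
$$W(\eta)=\int_Xe^{-m^\eta}\omega^n=\int_{\mathbb R}v_\eta(a)e^{-a}\,da$$
is finite and independent of the admissible metric. For a shrinker, we now fix the constant in $\phi$ by requiring
$$\mu:=e^{-\phi}=W(\xi)^{-1}e^{-f}\omega^n.\tag{3.1}$$
Then $\mu$ is a probability measure, and $\int e^{f/2}d\mu<\infty$ by Proposition 3.2. Admissibility gives
$$\mu\le C_N\nu_N\ \text{ for every }N,\qquad\text{hence}\qquad e^{\rho}\in L^p(\mu)\ \text{ for every }p<\infty.\tag{3.2}$$

**Proposition 3.3.** *For a shrinker, $|\phi-\phi_*|+|f|\le Ce^{C\rho}$.*

*Proof.* There is a compact set $Q\subset X_{\rm reg}$ of positive measure such that
$$\sup_{\{\rho\le1\}}h\le C\Big(1+\int_Q|h|\,d\mu\Big)\quad\text{whenever }\phi+h\text{ is psh}.\tag{3.3}$$
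To see this, pass to a log resolution. Cover the preimage of $\{\rho\le1\}$ by finitely many polydiscs in which the exceptional set lies in the coordinate hyperplanes. The iterated Poisson inequality bounds a psh function on each polydisc by its $L^1$ norm on a slightly larger product of annuli. That product avoids the exceptional set.

Take $\eta=\xi$ and $h_s=\gamma_s^*\phi-\phi$ for $s\ge0$. Since $\gamma_s^*\mu=e^{-h_s}\mu$,
$$\int_Qe^{\frac12\partial_sh_s-h_s}\,d\mu=\int_{\gamma_sQ}e^{f/2}\,d\mu\le C.$$
Let $I(s)$ be the $\mu$-average of $h_s$ over $Q$. Jensen's inequality gives $I'\le2I+C$, so $I(s)\le Ce^{2s}$.

Also $h_s\ge-Cs$, because $f$ is bounded below. Thus (3.3) gives $|h_s|\le Ce^{2s}$ on $\{\rho\le1\}$. The bound for $\phi-\phi_*$ follows from (2.3) and (2.4). Finally $-C\le f\le h_1$, and (2.1) gives the bound for $f$. ∎

## 4. Reductivity

Fix a shrinker. In this section, "invariant" means $T_\xi$-invariant. Put
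$$\Box u=\operatorname{tr}_\omega i\partial\bar\partial u-\tfrac12\langle\nabla f,\nabla u\rangle .$$
This operator is symmetric with respect to $\mu$, and $-\int u\,\Box u\,d\mu=\int|\bar\partial u|^2d\mu$ for real $u\in C_c^\infty(X_{\rm reg})$. If $u$ is smooth and invariant, then $\theta_{\nabla^{1,0}u}=-\Box u$.

**Lemma 4.1.** *Let $u\in L^2(\mu)$ be real and invariant, with $\int u\,d\mu=0$. Suppose its distributional derivative on $X_{\rm reg}$ is square integrable, and*
$$\int|\bar\partial u|^2d\mu\le\int u^2d\mu.\tag{4.1}$$
*Then $u$ is smooth on $X_{\rm reg}$, the field $V=\nabla^{1,0}u$ lies in $\mathfrak g$, and $\theta_V=u$.*

*Proof.* Let $\chi\in C_c^\infty(X_{\rm reg})$ be real and invariant. For small $\varepsilon$, put $\phi'=\phi+\varepsilon\chi$ and $\omega'=i\partial\bar\partial\phi'$. We claim that every invariant $v$ with $v,\bar\partial v\in L^2$ satisfies
$$\min_{c\in\mathbb C}\int|v-c|^2e^{-\phi'}\le\int|\bar\partial v|^2_{\omega'}e^{-\phi'}.\tag{4.2}$$

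Apply the Hörmander–Demailly estimate for $-K_X$-valued $(n,1)$-forms [De, VIII.6.1] on a dense affine open subset of $X_{\rm reg}$. The estimate does not require $\omega'$ to be complete. It yields a holomorphic function $h$ for which $\int|v-h|^2e^{-\phi'}$ is at most the right side of (4.2). Being $L^2$, $h$ extends to $X_{\rm reg}$, and then to $X$. Averaging over $T_\xi$ replaces $h$ by a constant without increasing the integral. This proves (4.2).

By (4.1), equality holds in (4.2) for $v=u$ and $\varepsilon=0$. Varying $v$ gives $\Box u=-u$ against invariant test functions, and hence against all test functions by averaging. So $u$ is smooth and $\theta_V=u$.

Next keep $v=u$ and differentiate in $\varepsilon$ at $0$. This gives
$$\int\big(\chi_{j\bar k}V^j\overline{V^k}+\chi|V|^2-\chi u^2\big)\,d\mu=0.\tag{4.3}$$
Using $\theta_V=u$ and $u_{\bar k}=\phi_{j\bar k}V^j$, direct differentiation gives the Bochner identity
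$$e^{\phi}\,\partial_j\partial_{\bar k}\big(V^j\overline{V^k}e^{-\phi}\big)=u^2-|V|^2+\partial_{\bar k}V^j\,\partial_j\overline{V^k}.$$
The last term equals $|\bar\partial V|^2$, because $\nabla_{\bar k}\nabla_{\bar l}u$ is symmetric. Integrating (4.3) by parts now gives $\int\chi|\bar\partial V|^2d\mu=0$ for all invariant $\chi$. Hence $V$ is holomorphic. It commutes with $\xi$ because $u$ and $\omega$ are invariant. ∎

**Proposition 4.2.** *For $V\in\mathfrak g$, the function $\theta_V$ lies in $L^2(\mu)$ and has mean zero. The group $K$ is compact, and $G^\circ=(K^\circ)^{\mathbb C}$. In particular, every compact torus in $G$ is $G^\circ$-conjugate into $K$.*

*Proof.* Put $g_\tau=\exp(\tau V)$, $w_\tau=g_\tau^*\phi-\phi$ and $u=2\operatorname{Re}\theta_V$. These functions are invariant.

*Step 1: integrability.* By (2.1) and Proposition 3.3, $|w_\tau|\le Ce^{C\rho}$ for $|\tau|\le2$. For fixed $x$, the function $w_\tau(x)$ is subharmonic in $\tau$, and $\partial_\tau w_\tau=\theta_V\circ g_\tau$. The interior energy estimate for bounded subharmonic functions gives
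$$\int_{|\tau|<1}|\theta_V(g_\tau x)|^2\,dA(\tau)\le Ce^{C\rho(x)}.$$
Integrate against $\nu=\nu_N$ with $N$ large, and use its quasi-invariance. We obtain $\theta_V\in L^2(\nu)$.

The same argument applies to
$$\tfrac12\int_0^1|\nabla f|^2\circ\gamma_s\,ds=f\circ\gamma_1-f\le Ce^{C\rho}$$
and gives $|\nabla f|\in L^2(\nu)$. By (3.2),
$$\int e^{p\rho}|\nabla f|^2\,d\mu<\infty\quad\text{for every }p.\tag{4.4}$$

For real $t$, we have $w_t=\int_0^tu\circ g_\sigma\,d\sigma$. Composition with $g_\sigma$ is locally uniformly bounded on $L^2(\nu)$, and therefore strongly continuous. Hence $w_t/t\to u$ in $L^2(\nu)$, and so in $L^2(\mu)$.

Also $g_t^*\mu-\mu=-\int_0^tg_\sigma^*(u\mu)\,d\sigma$. Taking total masses gives $\int u\,d\mu=0$. Replacing $V$ by $iV$ treats $\operatorname{Im}\theta_V$.

*Step 2: the reverse Poincaré inequality.* Fix a small real $t$ and write $w=w_t$. Since $g_t$ commutes with $\gamma_s$, we have $f\circ g_t-f=\frac12\langle\nabla f,\nabla w\rangle$. By (3.1),
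$$\operatorname{tr}_\omega i\partial\bar\partial w\ \ge\ \log\frac{(\omega+i\partial\bar\partial w)^n}{\omega^n}=\tfrac12\langle\nabla f,\nabla w\rangle-w .$$
Thus $\Box w+w\ge0$. Multiplying by $\chi^2w_+$, with $\chi$ compactly supported in $X_{\rm reg}$, gives
$$\int|\bar\partial(\chi w_+)|^2d\mu\le\int\chi^2w_+^2\,d\mu+\int|\bar\partial\chi|^2w_+^2\,d\mu .$$

Take $\chi=\zeta(f/\ell)\chi_k$. Here $0\le\zeta\le1$ equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and $\chi_k$ comes from (P5). First let $k\to\infty$, using that $w$ and $f$ are locally bounded on $X$. Then let $\ell\to\infty$, using (4.4). We get
$$\int|\bar\partial (w_t)_+|^2d\mu\le\int(w_t)_+^2\,d\mu .$$

Divide by $t^2$. Letting $t\downarrow0$, Step 1 and Fatou's lemma give $\int_{\{u>0\}}|\bar\partial u|^2d\mu\le\int_{\{u>0\}}u^2d\mu$. Letting $t\uparrow0$ gives the same inequality on $\{u<0\}$. Since $du=0$ almost everywhere on $\{u=0\}$, (4.1) holds.

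*Step 3: the groups.* The Lie algebra of $K$ is $\mathfrak k=\{V\in\mathfrak g:\operatorname{Re}\theta_V=0\}$. By Lemma 4.1, the real and imaginary parts of any $\theta_V$ are themselves of the form $\theta_{V'}$ with $V'\in\mathfrak g$. The map $V\mapsto\theta_V$ is complex linear and injective, so $\mathfrak g=\mathfrak k\oplus i\mathfrak k$.

The closed subgroup $K\subset GL(E)$ preserves the Hermitian forms $\int|z|^2d\mu$ on $E\cap A_0$ and $\int|s|^2e^{-q\phi}d\mu$ on $E\cap A_1$. These are finite by admissibility and (3.2). So $K$ is compact. The complexification of $K^\circ$ is an algebraic subgroup of $G^\circ$ of full dimension, and hence equals $G^\circ$. ∎

**Proposition 4.3.** *If $(\omega_0,\xi_0)$ and $(\omega_1,\xi_1)$ are shrinkers on $X$ and $[\xi_0,\xi_1]=0$, then $\xi_0=\xi_1$.*

*Proof.* Let $T=T_{\xi_0}T_{\xi_1}$. By Proposition 4.2, after pulling back $\omega_i$ by an element of $\operatorname{Aut}(X,\xi_i)$, we may assume that both metrics are $T$-invariant. By (F) and Lemma 2.1, both are admissible for the same $\rho$ and $\phi_*$. They therefore define the same numbers $W(\xi_0)$ and $W(\xi_1)$.

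The function $m_0^{\xi_1-\xi_0}$ has $\mu_0$-mean zero by Proposition 4.2. If $\xi_0\ne\xi_1$, it is nonconstant, and Jensen's inequality gives
$$\frac{W(\xi_1)}{W(\xi_0)}=\int e^{-m_0^{\xi_1-\xi_0}}\,d\mu_0>1 .$$
Exchanging the indices gives a contradiction. ∎

## 5. Uniqueness for a fixed soliton field

Let $\Sigma=\{\tau\in\mathbb C:0<\tau+\bar\tau<1\}$, and write $t=\tau+\bar\tau$. A family of metrics $\psi_t$ is a *subgeodesic* if $(\tau,x)\mapsto\psi_t(x)$ is psh on $\Sigma\times X_{\rm reg}$. Such a family is pointwise convex in $t$.

We need the following form of Berndtsson's convexity theorem. Its deduction from optimal $L^2$ extension follows Guan–Zhou [GuZh].

**Lemma 5.1.** *Let $\psi_t$ be a locally bounded, $T_\xi$-invariant subgeodesic. If $L(t)=-\log\int_Xe^{-\psi_t}$ is finite and continuous, then it is convex.*

*Proof.* Let $U\subset X_{\rm reg}$ be a dense affine open set with trivial canonical bundle, and let $D\Subset\Sigma$ be a disc centred at $\tau_0$. The optimal extension theorem on Stein manifolds [GuZh] gives $h\in\mathcal O(D\times U)$ with $h(\tau_0,\cdot)=1$ and
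$$\frac1{|D|}\int_D\int_U|h|^2e^{-\psi_t}\,dA(\tau)\le e^{-L(t_0)}.$$
The function $h$ extends to $D\times X$. Averaging over $T_\xi$ preserves the inequality and makes $h$ a function of $\tau$ alone. Jensen's inequality and the subharmonicity of $\log|h|^2$ then show that the mean of $L$ over $D$ is at least $L(t_0)$. ∎

**Theorem 5.2.** *If $(\omega_0,\xi)$ and $(\omega_1,\xi)$ are shrinkers on $X$, then $\omega_1=g^*\omega_0$ for some $g\in G^\circ$.*

*Proof.* Let $T\supset T_\xi$ be a maximal compact torus of $G$. By Proposition 4.2, we may assume that both metrics are $T$-invariant. Normalize $\phi_i,f_i,\mu_i$ as in (3.1). The constant $W(\xi)$ is the same for both. By Proposition 3.3 and (3.2), the function $w=\phi_1-\phi_0$ lies in $L^p(\mu_0)\cap L^p(\mu_1)$ for every $p<\infty$.

*Step 1: the geodesic.* For $\lambda\in\mathbb R$, let $P_\lambda$ be the largest psh metric below $\min(\phi_0,\phi_1-\lambda)$. It is locally bounded, by Lemma 3.1(2) and (5) with $a$ large.

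Let $\phi_t$ be the largest subgeodesic below $(1-t)\phi_0+t\phi_1$. It is $T$-invariant, and
$$\phi_t\ge P_\lambda+\lambda t\quad\text{for all }\lambda.\tag{5.1}$$

Given a compact set $Q\subset X_{\rm reg}$, choose $a$ large with $f_0,f_1<a$ on $Q$, and choose $C\ge\sup|\phi_0^a-\phi_1^a|$. Then $P_{-C}\ge\phi_0^a$ and $P_C\ge\phi_1^a-C$. Consequently
$$|\phi_t-\phi_0|\le C_Q\,t,\qquad|\phi_t-\phi_1|\le C_Q(1-t)\qquad\text{on }Q.\tag{5.2}$$
By convexity, the one-sided derivatives $u_0=\dot\phi_{0+}$ and $u_1=\dot\phi_{1-}$ exist and satisfy $u_0\le w\le u_1$. They are locally bounded on $X_{\rm reg}$. By (5.1),
$$u_0\ge\lambda\ \text{ on }\{P_\lambda=\phi_0\},\qquad u_1\le\lambda\ \text{ on }\{P_\lambda=\phi_1-\lambda\}.\tag{5.3}$$

*Step 2: comparison of the endpoint velocities.* Fix $\lambda$ and a generic $a$ with $X_a\ne\emptyset$. Let $\psi\le P_\lambda$ be the largest psh metric below $\min(\phi_0^a,\phi_1^a-\lambda)$.

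By Lemma 3.1(5), $\psi\ge\phi_0^a-C$. Apply (P4) to $\psi$ and $\phi_0^{a'}$, and let $a'\uparrow a$. This gives $\int_{X_a}\operatorname{MA}(\psi)\ge v_\xi(a)$.

On the other hand, (P1)–(P3) give, on $X_a$,
$$\operatorname{MA}(\psi)\le\mathbf 1_{\{\psi=\phi_0^a\}}\operatorname{MA}(\phi_0^a)+\mathbf 1_{\{\psi=\phi_1^a-\lambda\}}\operatorname{MA}(\phi_1^a).$$
Using Lemma 3.1(2), (3) and (5.3), we obtain
$$v_\xi(a)\le\int_{\{f_0<a,\ u_0\ge\lambda\}}\omega_0^n+\int_{\{f_1<a,\ u_1\le\lambda\}}\omega_1^n .$$
This also holds when $X_a=\emptyset$, since then $v_\xi(a)=0$. Integrating against $W(\xi)^{-1}e^{-a}da$ yields
$$1\le\mu_0(u_0\ge\lambda)+\mu_1(u_1\le\lambda).\tag{5.4}$$

In particular,
$$\mu_0(u_0<\lambda)\le\mu_1(w\le\lambda),\qquad \mu_1(u_1>\lambda)\le\mu_0(w\ge\lambda).$$
Together with $u_0\le w\le u_1$, this shows that $u_i\in L^p(\mu_i)$ for all $p<\infty$. Integrating the inequality (5.4) between distribution functions gives
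$$\int u_0\,d\mu_0\ge\int u_1\,d\mu_1.\tag{5.5}$$

*Step 3: a second-order estimate at $t=0$.* For $\Lambda>0$, consider the subgeodesic $\psi_t=\max(\phi_t,\phi_0-\Lambda t)$. Since $e^{-\psi_t}\le e^\Lambda\mu_0$, its total mass is continuous on $[0,1]$, and it equals $1$ at $t=0$. Lemma 5.1 and Chebyshev's inequality give
$$\int e^{-\psi_t}\ge\Big(\int e^{-\psi_1}\Big)^t\ge\mu_1(w\ge-\Lambda)\ge1-C\Lambda^{-3}.$$

Put $y_t=\phi_t-\phi_0$ and $\mathcal E(y)=e^{-\max(y,-1)}$. For each $t$, take $\Lambda=1/t$. The last inequality becomes
$$\int\mathcal E(y_t)\,d\mu_0\ge1-Ct^3.$$
The function $\mathcal E$ is nonincreasing, and $|\mathcal E(y)-1+y|\le Cy^2$ on $\mathbb R$. By convexity, $y_t\ge tu_0$. Dominated convergence therefore gives
$$0\le\int\big(\mathcal E(tu_0)-\mathcal E(y_t)\big)\,d\mu_0\le-t\int u_0\,d\mu_0+\frac{t^2}2\int u_0^2\,d\mu_0+o(t^2).\tag{5.6}$$

It follows that $\int u_0\,d\mu_0\le0$. Reversing time gives $\int u_1\,d\mu_1\ge0$. By (5.5), both integrals vanish.

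The integrand in the middle of (5.6) is nonnegative. On a compact subset of $X_{\rm reg}$, it equals $(1+O(t))(y_t-tu_0)$ by (5.2). Thus, for $\chi\in C_c^\infty(X_{\rm reg})$ with $0\le\chi\le1$,
$$\limsup_{t\downarrow0}\frac2{t^2}\int\chi\,(y_t-tu_0)\,d\mu_0\le\int u_0^2\,d\mu_0.\tag{5.7}$$

*Step 4: the reverse Poincaré inequality for $u_0$.* All norms in this step refer to $\omega_0$ and $\mu_0$. Let $V$ be a smooth $(1,0)$-field with compact support in $X_{\rm reg}$, and choose $\chi$ as above with $\chi=1$ near that support. Positivity of the complex Hessian in the direction $\partial_\tau-V$ means that, as distributions,
$$\ddot y-2\operatorname{Re}(V\dot y)+|V|^2+y_{j\bar k}V^j\overline{V^k}\ge0 .$$

Pair this with $\chi\mu_0$. We get $\alpha''-\beta'+\kappa\ge0$ on $(0,1)$, where
$$\alpha(t)=\int\chi y_t\,d\mu_0,\qquad\beta(t)=2\operatorname{Re}\langle Vy_t,\mu_0\rangle,\qquad\kappa(t)=\|V\|^2+O(t).$$
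The brackets denote the distributional pairing, so all space derivatives fall on smooth compactly supported data. The estimate for $\kappa$ follows from (5.2).

The function $\alpha$ is convex, with $\alpha(0)=0$ and $\alpha'(0+)=\int\chi u_0\,d\mu_0$. Also $\beta(t)=2t\operatorname{Re}\langle Vu_0,\mu_0\rangle+o(t)$. Integrating the differential inequality twice gives
$$\alpha(t)-t\alpha'(0+)\ge\frac{t^2}2\Big(2\operatorname{Re}\langle Vu_0,\mu_0\rangle-\|V\|^2\Big)+o(t^2).$$
By (5.7),
$$2\operatorname{Re}\langle Vu_0,\mu_0\rangle-\|V\|^2\le\|u_0\|^2 .$$
Optimizing over complex multiples of $V$ gives $|\langle Vu_0,\mu_0\rangle|\le\|u_0\|\,\|V\|$. By the Riesz representation theorem, $du_0$ is square integrable and $u_0$ satisfies (4.1).

*Step 5: conclusion.* By Lemma 4.1, $u_0$ agrees almost everywhere with a smooth $T$-invariant function $u$. The field $V=\nabla^{1,0}u$ lies in $\mathfrak g$, and $\theta_V=u$ with respect to $\phi_0$.

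Hence $\eta=J\nabla u$ preserves $\phi_0$ and commutes with $T$. The stabilizer of $\phi_0$ in $G$ is compact and $T$ is maximal, so $\eta\in\operatorname{Lie}T$. Moreover $m_0^\eta=u$.

Put $\tilde\phi_t=(\gamma^\eta_{-t})^*\phi_t$. By $T$-invariance, this is the pullback of $\phi_t$ under $(\tau,x)\mapsto(\tau,\exp(-\tau V)x)$. It is therefore a subgeodesic. By (5.2), it tends to $\phi_0$ as $t\to0$ and to $(\gamma^\eta_{-1})^*\phi_1$ as $t\to1$. As $t\downarrow0$,
$$\frac{\tilde\phi_t-\phi_0}t=\frac{y_t}{t}\circ\gamma^\eta_{-t}+\frac{(\gamma^\eta_{-t})^*\phi_0-\phi_0}t\longrightarrow u-u=0\quad\text{in }L^1_{\rm loc}(X_{\rm reg}).$$

The left side is nondecreasing in $t$, so it is nonnegative almost everywhere. Letting $t\to1$ gives $(\gamma^\eta_{-1})^*\phi_1\ge\phi_0$. Both metrics define probability measures, so they are equal. ∎

**Proof of Theorem A(1).** For $g\in G$, apply Theorem 5.2 to $\omega$ and $g^*\omega$. This gives $G=KG^\circ$. With Proposition 4.2, we obtain $G=K\exp(i\mathfrak k)=K^{\mathbb C}$. In particular, $K$ is maximal compact in $G$. ∎

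## 6. Compact groups of biholomorphisms

### 6.1 Formal automorphisms

Fix a shrinker $(\omega,\xi)$ on $X$. Let $\hat A=\bigoplus_d\hat A_d$, let $\mathfrak m$ be its unique maximal graded ideal, and let $\mathcal G$ be its group of graded $\mathbb C$-algebra automorphisms. The algebras $\hat A/\mathfrak m^k$ are finite-dimensional, and $\hat A$ is their inverse limit in each degree. Thus
$$\mathcal G=\varprojlim\operatorname{Aut}_{\rm gr}(\hat A/\mathfrak m^k),$$
and we give it the inverse limit topology.

Let $\mathcal G_k$ be the image of $\mathcal G$ at level $k\ge2$. The images of the higher levels in level $k$ form a decreasing sequence of algebraic groups, which stabilizes. By the Mittag-Leffler argument, the stable image is $\mathcal G_k$. So $\mathcal G_k$ is a linear algebraic group.

The kernel $U_k$ of $\mathcal G_{k+1}\to\mathcal G_k$ acts trivially on $\mathfrak m/\mathfrak m^2$, and is therefore unipotent. Consequently every compact subgroup of $\mathcal G$ injects into $\mathcal G_2$ and is a Lie group. Call such a subgroup *full* if its image is maximal compact in $\mathcal G_2$.

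**Lemma 6.1.** *Every compact subgroup of $\mathcal G$ lies in a full one. Any two full subgroups are conjugate.*

*Proof.* We use the Cartan–Iwasawa–Malcev theorem. In a Lie group with finitely many components, every compact subgroup lies in a maximal one, and the maximal ones are conjugate. In an extension of a compact group by a unipotent group $U$, the maximal compact subgroups are complements to $U$ and are conjugate under $U$.

Let $H$ be compact, with images $H_k$. Choose a maximal compact subgroup $M_2\supset H_2$ of $\mathcal G_2$. Inductively, choose a maximal compact subgroup $M_{k+1}\supset H_{k+1}$ of the preimage of $M_k$. The maps $M_{k+1}\to M_k$ are isomorphisms, so $\varprojlim M_k$ is full and contains $H$.

Given two full subgroups, first conjugate so that their images in $\mathcal G_2$ agree. If their images agree at level $k$, conjugation by a lift of an element of $U_k$ makes them agree at level $k+1$. The product of these conjugating elements converges in $\mathcal G$. ∎

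**Proposition 6.2.** *The subgroup $K\times S^1\subset G\times\mathbb C^*\subset\mathcal G$ is full.*

*Proof.* Let $M\supset K\times S^1$ be full. By (F), the centralizer $Z_M(T_\xi)$ preserves $A$, so it lies in $G\times\mathbb C^*$. It is compact there, because $E$ injects into $\hat A/\mathfrak m^k$ for large $k$. Theorem A(1) gives
$$Z_M(T_\xi)=K\times S^1.$$

Let $T\supset T_\xi$ be a maximal torus of $K$. Any torus of $M$ containing $\tilde T=T\times S^1$ centralizes $T_\xi$. So $\tilde T$ is a maximal torus of $M$.

An element $\sigma$ of the normalizer $N_M(\tilde T)$ preserves the space of $\tilde T$-finite vectors, which is $A$. Thus $\sigma=(g,c)$, where $g$ is an automorphism of $X$ normalizing $T$. The field $g_*\xi\in\operatorname{Lie}T$ is the soliton field of $(g^{-1})^*\omega$, and it commutes with $\xi$. By Proposition 4.3, $g_*\xi=\xi$.

So $N_M(\tilde T)$ centralizes $T_\xi$. In particular, $\xi$ is fixed by the Weyl group of $M^\circ$, and is therefore central in $\operatorname{Lie}M$. Conjugacy of maximal tori gives $M=M^\circ N_M(\tilde T)$. Hence $M=Z_M(T_\xi)=K\times S^1$. ∎

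**Proposition 6.3.** *Let $\xi'$ be a polarization of a space $X'$. Assume that the germs $(X',F_{\xi'})$ and $(X,F_\xi)$ are biholomorphic. Let $H\subset\operatorname{Aut}(X')$ be a compact subgroup preserving $F_{\xi'}$.*

1. *$H$ is isomorphic to a closed subgroup of $K$.*
2. *If $H\supset T_{\xi'}$, there is a biholomorphism $g:X'\to X$ with $gHg^{-1}\subset K$.*

*Proof.* Use the same $q$ for both spaces. The isomorphism of germs induces a graded isomorphism $\sigma:\hat A'\to\hat A$.

The group $H$ acts on $\hat A'$. This action is continuous at each finite level, since each graded piece of that level is a quotient of the Fréchet space of holomorphic sections by a closed subspace. By Lemma 6.1 and Proposition 6.2, we can change $\sigma$ so that
$$\sigma H\sigma^{-1}\subset K\times S^1.$$

An element of $H$ mapping into $S^1$ acts by a scalar on each $A'_d$, so it acts trivially on $X'$. Projection to $K$ is therefore injective. This proves (1).

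For (2), conjugate further so that $T':=\sigma T_{\xi'}\sigma^{-1}$ lies in $\tilde T$. By (F), $\sigma(A')$ is the space of $T'$-finite vectors. It contains $A$, since $T'\subset\tilde T$.

Conversely, each $T'$-weight space in $\hat A_d$ is finite-dimensional and $\tilde T$-invariant, so it lies in $A_d$. Hence $\sigma(A')=A$. Taking $\operatorname{Proj}$ gives the required map $g$. ∎

### 6.2 Central fibres

The next two lemmas do not involve a metric.

**Lemma 6.4.** *If $\xi$ is a polarization and $H\supset T_\xi$ is a compact subgroup of $\operatorname{Aut}(X)$, then $H$ preserves $F_\xi$.*

*Proof.* Consider the $H$-invariant function
$$p(x)=\int_H\sum_i|z_i(hx)|^2\,dh .$$
Holomorphic functions are constant on the compact connected analytic set $F_\xi$. So $p$ equals a constant $c$ there.

Let $x\notin F_\xi$. Along the complex flow of $\xi$ through $x$, the integrand is subharmonic for every $h$. At any given point of the flow, it is strictly subharmonic for $h$ near the identity. Since $p$ is $T_\xi$-invariant, $s\mapsto p(\gamma_sx)$ is strictly convex. It tends to $c$ as $s\to-\infty$, so $p(x)>c$. Thus $F_\xi=\{p=c\}$ is $H$-invariant. ∎

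**Lemma 6.5.** *For any two polarizations $\xi,\xi'$ of $X$, the germs $(X,F_\xi)$ and $(X,F_{\xi'})$ are biholomorphic.*

*Proof.* Analytically, both fibrations are the Remmert reduction $\pi:X\to Y$. Let $o,o'$ be their vertices.

Holomorphic vector fields on $X$ descend to $Y$. Let $\delta(y)$ be the dimension of the span of their values in the Zariski tangent space $T_yY$. This function is lower semicontinuous. By Grauert's coherence theorem and Cartan's Theorem A, global vector fields generate the module of germs of vector fields along $\pi^{-1}(y)$. So $\delta(y)$ depends only on the germ of $X$ along that fibre.

Since $\gamma^\xi_{-s}o'\to o$, we have $\delta(o')\ge\delta(o)$. By symmetry, $\delta(o')=\delta(o)=:k$.

Choose vector fields $V_1,\dots,V_k$ on $X$, and $k$ of the $\xi$-homogeneous coordinates, say $z_1,\dots,z_k$, such that the matrix $(V_iz_j)(o)$ is invertible. Put $y=\gamma_{-s}^\xi o'$ with $s$ large. By the implicit function theorem, small complex flows of the $V_i$ move $y$ to a point $y'$ near $o$ with
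$$z_1(y')=\dots=z_k(y')=0.$$
These flows are defined near the compact fibre $F_\xi$. Hence the germs of $X$ over $o'$, $y$ and $y'$ are biholomorphic, and $\delta(y')=k$.

Suppose $y'\ne o$. Then $\xi^{1,0}(y')$ is nonzero and annihilates $z_1,\dots,z_k$. It is therefore independent of the $V_i(y')$, which gives $\delta(y')\ge k+1$. This contradiction shows that $y'=o$. ∎

## 7. Proofs of the main results

**Proof of Theorem A(2)–(4).** Part (4) is Proposition 6.3(1) with $(X',\xi')=(X,\xi)$.

For (3), suppose a compact group $H$ contains $T_{\xi'}$ for some polarization $\xi'$. Lemmas 6.4 and 6.5 allow us to apply Proposition 6.3(2), so $H$ is conjugate into $K$. If $H$ preserves $\xi'$, apply this to the compact group $HT_{\xi'}$. Conversely, if $gHg^{-1}\subset K$, then $H$ preserves the polarization $(g^{-1})_*\xi$.

For (2), let $H\supset K$ be compact. By (3), $gHg^{-1}\subset K\subset H$ for some $g$. Thus $H$ is a compact Lie group, and its subgroup $gHg^{-1}$ has the same dimension and the same number of components. The three groups are therefore equal. ∎

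**Proof of Theorem B.** The case $[\xi,\xi']=0$ follows from Proposition 4.3 and Theorem 5.2.

Now let $(\omega',\xi')$ be a shrinker on a space $X'$ whose germ along $F_{\xi'}$ is biholomorphic to $(X,F_\xi)$. When $X'=X$, this hypothesis holds by Lemma 6.5. Proposition 6.3(2), applied to $H=T_{\xi'}$, gives a biholomorphism $g:X'\to X$ with $g_*\xi'\in\operatorname{Lie}K$. This field commutes with $\xi$, so we are in the first case. ∎

**Proof of Corollary C.** The cone over a compact Sasaki manifold is a normal affine variety, positively graded by its Reeb field. In the Einstein case it is klt; see [CS, DS]. Let $r$ be the radial function. Then $\omega=\frac i2\partial\bar\partial r^2$ and $\xi=Jr\partial_r$ form a shrinker, with $\pi=\mathrm{id}$ and $f=r^2/2$ up to a constant. Its group $K$ is the holomorphic isometry group of $S$.

Part (1) is Theorem A(2). The Reeb field of any other Kähler cone structure on $X$ is a polarization, so (2) follows from Theorem A(3).

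For (3), choose $g$ with $gHg^{-1}\subset K$. Then $g_*\xi$ is a soliton field commuting with $\xi$, so $g_*\xi=\xi$ by Proposition 4.3. Hence $g\in G=KG^\circ$ and $H\subset G$. After multiplying $g$ on the left by an element of $K$, we have $g\in G^\circ$.

For (4), a singular vertex is the only singular point of $X$, so every automorphism fixes it. Apply Theorem A(4). ∎

**He's question.** Let $H$ be a maximal compact subgroup of $\operatorname{Aut}(X)$ whose Lie algebra contains $\xi$ in its centre. He asked whether the Sasaki–Einstein metric is invariant under every discrete subgroup $\Gamma\subset H$ with $\Gamma\cap H^\circ=\{1\}$.

By Corollary C(3), the answer is yes after pulling back the metric by a single element of $G^\circ$. The resulting metric has the same Reeb field and is invariant under all of $H$.

The pullback cannot be omitted. On the conifold $\{\sum_{i=1}^4z_i^2=0\}$, the cone potential is a multiple of $|z|^{4/3}$. A real reflection lies in $K\setminus K^\circ$, since it exchanges the two rulings of the quadric. A general $a\in SO(4,\mathbb C)$ conjugates it to a non-unitary involution. This involution lies in $H=aKa^{-1}$ and not in $H^\circ$, and it does not preserve the original metric.
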